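\documentclass[a4paper,11pt]{article}

\title{R.~Thompson's simple group~$V$:\\ a presentation with two generators and three relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{theorem}

\numberwithin{equation}{section}

\newcommand{\C}{\mathfrak{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gen}[1]{\langle #1 \rangle}
\newcommand{\ncl}[1]{\langle\!\langle #1 \rangle\!\rangle}
\newcommand{\qed}{\hspace*{\fill}$\square$}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\emptyset}{\varnothing}

\theorembodyfont{\slshape}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newenvironment{proof}[1][Proof]{%
  \begin{trivlist}\item\textsc{#1:}}{\qed\end{trivlist}}

\renewcommand{\theenumi}{(\roman{enumi})}
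\renewcommand{\labelenumi}{{\normalfont\theenumi}}

\begin{document}

\maketitle

\begin{abstract}
  We prove that R.~Thompson's infinite simple group~$V$ has a
  presentation with two generators and three relations.  The smallest
  presentation previously known, due to Bleak and Quick, has two
  generators and seven relations.  At least two relations are
  necessary, and we leave open whether two suffice.  The same
  construction presents each of Brin's groups~$nV$ with two generators
  and three relations.  It also embeds every finitely presented group
  in a group with two generators and three relations, so there is a
  three-relator group with unsolvable word problem.
\end{abstract}

\section{Introduction}

This article concerns the number of relations needed to define
R.~Thompson's group~$V$.  We determine that number to within one.

Thompson's own presentation for~$V$, recorded by Cannon, Floyd and
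Parry~\cite{CFP}, has four generators and fourteen relations.  Bleak
and Quick~\cite{BQ} treated~$V$ as a symmetric group on the clopen
subsets of Cantor space and obtained a presentation with three
generators and eight relations.  With the help of a computer they
reduced it to two generators and seven relations, and to our knowledge
this has not been improved.  For Brin's higher-dimensional
groups~$nV$~\cite{Brin-higher}, the presentations of Hennig and
Matucci~\cite{HM} were shortened by Quick~\cite{Quick} to two
generators and $2n^{2}+3n+13$ relations.  Quick asked whether the
number of relations can be made to grow at most linearly with~$n$.

Our approach is not to shorten a known list of relations.  Instead we
show that a single relation can do the work of an arbitrarily long
list.  The first of our three relations makes certain powers of the
generators commute.  The second then produces two infinite sequences
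of subgroups $Q_{0},Q_{1},\dots$ and $Z_{0},Z_{1},\dots$ such that
$Q_{i}$~commutes with~$Z_{j}$ whenever $i \neq j$.  The third is
essentially a long product with one factor from each of
$Q_{0},\dots,Q_{r}$, and the subgroups~$Z_{i}$ allow us to recover its
factors one at a time.

Several older ideas enter the argument.  Replacing two order relations
by one, at the cost of a central extension, is a familiar device for
finite groups; see Campbell and Robertson~\cite{CR}.  Guralnick,
Kantor, Kassabov and Lubotzky~\cite{GKKL} combine commuting elements of
coprime orders into one generator in order to save relations.  Our
first relation defines a one-relator group with centre, of the type
studied in~\cite{BT,MPS}.  Deducing infinitely many commutation
relations from a contraction is the mechanism behind the usual
two-relation presentation of Thompson's group~$F$ (see~\cite{CFP}).
Finally, our two generation lemmas are variants of results of Bleak,
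Elliott and Hyde~\cite{BEH}, which were developed further by Bleak,
Donoven, Harper and Hyde~\cite{BDHH}.

\subsection{A note on content}

Section~\ref{sec:prelims} describes the presentation and proves the
main theorems, subject to results that are established in
Sections~\ref{sec:gens}--\ref{sec:final}.  The central argument is in
Section~\ref{sec:third}.  No computer calculation is used.

\subsection{Statement of results and some notation}

Maps act on the right, $g^{h} = h^{-1}gh$ and $[g,h] =
g^{-1}h^{-1}gh$.  We write $\ncl{\,\cdot\,}$ for a normal closure and
$H_{2}(G)$ for the Schur multiplier $H_{2}(G,\Z)$.  Cantor space is
denoted by~$\C$, and a \emph{partition} always consists of finitely
many non-empty clopen sets.

\begin{thm}
  \label{thm:V}
  R.~Thompson's group~$V$ has a presentation with two generators and
  three relations.
\end{thm}

Since $V$~is perfect and not cyclic, each of its finite presentations
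has at least two generators, and at least as many relations as
generators.  Thus the least number of relations for~$V$ is $2$ or~$3$,
and the deficiency of~$V$ is $0$ or~$-1$, where the presentations
in~\cite{BQ} give~$-5$.  We have not been able to decide whether two
relations suffice.

Our second result answers Quick's question with a bound that does not
depend on~$n$.

\begin{thm}
  \label{thm:nV}
  For every $n \geq 2$, Brin's group~$nV$ has a presentation with two
  generators and three relations.
\end{thm}

Both theorems are cases of a general statement.  Let $\Omega$~be a
non-empty set.  Let $G$~be a group of permutations of $\C \times
\Omega$ that permutes the fibres $\{\omega\} \times \Omega$ and thereby
acts on~$\C$ by homeomorphisms.  For $V$ and~$nV$ the set~$\Omega$ is a
single point, and the reader may keep to that case until
Section~\ref{sec:examples}.  If $E \subseteq \C$ is clopen, we say that
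two maps \emph{agree on~$E$} when they agree on $E \times \Omega$.  An
element \emph{fixes}~$E$ if it agrees with the identity on~$E$, and it
is \emph{supported on~$E$} if it fixes $\C \setminus E$.  The elements
of~$G$ supported on~$E$ form a subgroup~$G(E)$.  A \emph{$G$-map}
from~$E$ to a clopen set~$F$ is a bijection $E \times \Omega \to F
\times \Omega$ that agrees with some element of~$G$ on each part of a
partition of~$E$.  We call~$G$ \emph{admissible} if
\begin{itemize}
\item[A1.] every $G$-map from~$\C$ to~$\C$ belongs to~$G$;
\item[A2.] $G$~is transitive on the non-empty proper clopen subsets
  of~$\C$; and
\item[A3.] $G$~is finitely presented, and each proper normal subgroup
  of~$G$ acts trivially on~$\C$.
\end{itemize}
When $\Omega$~is a point, A3~says that $G$~is finitely presented and
simple.

\begin{thm}
  \label{thm:general}
  Let $G$~be an admissible group and let $\mu$~be the least number of
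  generators of~$H_{2}(G)$.  Then $G$~has a presentation with two
  generators and $\mu+3$ relations.  Every finite presentation of~$G$
  has at least $\mu+2$ relations.
\end{thm}

The reason for allowing a general set~$\Omega$ is the following
consequence.

\begin{cor}
  \label{cor:embed}
  Every finitely presented group embeds in a group with two generators
  and three relations.  In particular, some group with two generators
  and three relations has unsolvable word problem.
\end{cor}

For comparison, Borisov's group with unsolvable word
problem~\cite{Borisov} has twelve relations, and Kegel, Li and
Ren~\cite{KLR} recently lowered this number to nine.

\section{Preliminaries and the proofs of the main theorems}
\label{sec:prelims}

From now until Section~\ref{sec:examples}, $G$~denotes an admissible
group.

\subsection{Admissible groups}

Composites, inverses and disjoint unions of $G$-maps are $G$-maps.
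There is a $G$-map between any two non-empty clopen sets: split each of
them in two and apply~A2 to the pieces.  Together with~A1, this gives
the following.

\begin{lemma}
  \label{lem:basic}
  Let $E$~be a non-empty clopen set.
  \begin{enumerate}
  \item
    \label{basic:iso}
    Conjugation by a $G$-map from~$\C$ to~$E$ is an isomorphism $G \to
    G(E)$.  Hence $G(E)$~is finitely presented, and each of its proper
    normal subgroups acts trivially on~$\C$.
  \item
    \label{basic:trans}
    If $E_{1},\dots,E_{r}$ and $F_{1},\dots,F_{r}$ are partitions
    of~$E$, there exists $g \in G(E)$ with $E_{i}g = F_{i}$ for
    all~$i$.
  \item
    \label{basic:cycle}
    If $E_{1},\dots,E_{r}$ is a partition of~$E$ with $r \geq 2$, then
    $G(E)$~contains an element of order~$r$ that maps $E_{1} \to E_{2}
    \to \dots \to E_{r} \to E_{1}$.  It can be chosen to agree
    on~$E_{1}$ with any given $G$-map from~$E_{1}$ to~$E_{2}$. \qed
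  \end{enumerate}
\end{lemma}

We call an element as in~\ref{basic:cycle} a \emph{cycle} on
$(E_{1},\dots,E_{r})$.  The next two lemmas are proved in
Section~\ref{sec:gens}.

\begin{lemma}
  \label{lem:union}
  If $E$ and~$F$ are clopen sets with $E \cap F \neq \emptyset$, then
  $G(E \cup F) = \gen{G(E),G(F)}$.
\end{lemma}

\begin{lemma}
  \label{lem:twogen}
  Let $p \geq 3$.  The following holds for all sufficiently large
  integers~$q$.  Whenever $E'$ and~$E''$ are disjoint clopen subsets
  (possibly empty) of a clopen set~$E$ with $E' \cup E'' \neq E$, the
  group~$G(E)$ is generated by an element of order~$q$ that fixes~$E'$
  and an element of order~$p$ that fixes~$E''$.
\end{lemma}

\subsection{Deriving the presentation}
\label{sec:derive}

We first fix some integers.  Choose $q'$ coprime to~$210$ and put $\ell
= 7q'$.  Then choose $q$ coprime to~$30$ with $10q \equiv 1
\pmod{\ell}$.  We take $q$ and~$q'$ large enough for
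Lemma~\ref{lem:twogen} to apply with $p = 5$ and with $p = 7$.  Write
\[
m = 10q = j\ell + 1 .
\]
Note that $3\ell$ and~$2m$ are coprime.

Partition~$\C$ into four sets $B$,~$D_{0}$, $D_{1}$ and~$D_{2}$, and
put
\[
X = D_{0} \cup D_{1} \cup D_{2}, \qquad
U = B \cup D_{0}, \qquad
W = D_{1} \cup D_{2} = \C \setminus U .
\]
Let $a$~be a cycle on $(D_{0},D_{1},D_{2})$.  Choose a non-empty proper
clopen subset~$W_{0}$ of~$D_{0}$, and put $W_{1} = W_{0}a$ and $W_{2} =
W_{0}a^{2}$.  Partition $Y = D_{2} \setminus W_{2}$ into
$O_{1},O_{2},O_{3}$, and partition~$B$ into $B_{0},B_{1},B_{2}$.  Using
Lemmas~\ref{lem:basic} and~\ref{lem:twogen}, choose
\begin{itemize}
\item a cycle~$e$ on $(W_{1},W_{2},O_{1},O_{2})$ that agrees with~$a$
  on~$W_{1}$;
\item a cycle~$d$ on $(D_{0} \cup B_{1},\, B_{2})$;
\item generators $h,k$ of~$G(Y)$, of orders $q$ and~$5$ respectively,
  such that $h$~fixes $O_{1} \cup O_{2}$;
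\item generators $h',k'$ of $G(D_{0} \cup B_{0} \cup B_{1})$, of orders
  $q'$ and~$7$ respectively, such that $h'$~fixes~$D_{0}$ and
  $k'$~fixes~$B_{0}$.
\end{itemize}
Now define
\begin{equation}
  b = h' \, (k')^{d}, \qquad
  y = e \, h \, k^{a^{-1}} d, \qquad
  c = y^{2} .
  \label{eq:byc}
\end{equation}
The two factors of~$b$ are supported on $B_{0} \cup B_{1}$ and
on~$B_{2}$, so $b$~lies in~$G(B)$ and has order~$\ell$.  The four
factors of~$y$ are supported on the disjoint sets
\[
W_{1} \cup W_{2} \cup O_{1} \cup O_{2}, \qquad O_{3}, \qquad
D_{1} \setminus W_{1}, \qquad U .
\]
Hence $y$~has order~$2m$ and agrees with~$a$ on~$W_{1}$, while $c$~lies
in~$G(W)$ and $c^{m/2} = e^{2}$.  Finally, let $x = ab^{i}$ where $3i
\equiv 1 \pmod{\ell}$.  As $a$ and~$b$ commute, $x$~has order~$3\ell$
and
\begin{equation}
  a = x^{\ell^{2}}, \qquad b = x^{3}, \qquad c = y^{2} .
  \label{eq:abc}
\end{equation}
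The following is verified in Section~\ref{sec:gens}.

\begin{prop}
  \label{prop:gens}
  We have $\gen{a,c} = G(X)$, \ $\gen{b,b^{y}} = G(U)$ and $\gen{x,y} =
  G$.
\end{prop}

By this and Lemma~\ref{lem:basic}\ref{basic:trans}, there is a
word~$\kappa$ in $a$ and~$c$ that maps $W_{1} \cup W_{2}$ onto~$W$ and
maps $O_{1} \cup O_{2}$ onto~$W_{0}$.  Put
\begin{equation}
  \sigma = (c^{m/2})^{\kappa}, \qquad
  s_{1} = \sigma a, \qquad
  s_{2} = \sigma a^{2} .
  \label{eq:s}
\end{equation}
The involution~$\sigma$ interchanges $W$ and~$W_{0}$, so $Ws_{1} =
W_{1}$ and $Ws_{2} = W_{2}$.  Because $y$~agrees with~$a$ on~$W_{1}$,
the elements $s_{1}y$ and $s_{1}a = s_{2}$ agree on~$W$.  Thus
$s_{1}ys_{2}^{-1} \in G(U)$, and there is a word~$\beta$ in $b$
and~$b^{y}$ such that $s_{1}y = \beta s_{2}$ holds in~$G$.

From now on, except in Section~\ref{sec:gens}, we regard $x$ and~$y$ as
abstract generators, and $a$, $b$, $c$, $\kappa$, $\sigma$, $s_{1}$,
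$s_{2}$ and~$\beta$ as the words in $x$ and~$y$ just specified.  Define
\begin{equation}
  S = \gen{\, x,y \mid x^{3\ell} = y^{2m} = [x^{3},y^{2}] = 1, \;\;
    s_{1}y = \beta s_{2} \,} .
  \label{eq:S}
\end{equation}
These relations hold in~$G$, so there is an epimorphism $\pi \colon S
\to G$.  We write $\bar{g}$ for the image of~$g$ under~$\pi$ and
$N$~for the kernel of~$\pi$.  We shall use the subgroups
\[
A = \gen{a,c}, \qquad P = \gen{b,b^{y}}, \qquad Q = P^{\sigma}
\]
of~$S$.  Their images in~$G$ are $G(X)$, $G(U)$ and $G(\C \setminus
W_{0})$ respectively.  When we work in a quotient of~$S$, elements and
subgroups of~$S$ stand for their images there.

Two facts about~$S$ carry the proof.  The first is established in
Section~\ref{sec:third} and the second in Section~\ref{sec:final}.

\begin{prop}
  \label{prop:third}
  There exists $w \in N$ such that $\Gamma = S/\ncl{w}$ has the
  following properties:
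  \begin{enumerate}
  \item $\Gamma$~is perfect;
  \item the image of $P \cap N$ is central in~$\Gamma$;
  \item in~$\Gamma$, the element~$c$ is the product of an element
    of~$Q$ and a central element of~$N$.
  \end{enumerate}
\end{prop}

\begin{prop}
  \label{prop:central}
  Let $\Delta$~be a quotient of~$S$ through which $\pi$~factors.
  Suppose that $\Delta \to G$ is injective on~$P$, and that $c \in Q$
  in~$\Delta$.  Then the kernel of $\Delta \to G$ is central
  in~$\Delta$.
\end{prop}

\subsection{Proofs of the main theorems}

We use two standard facts.  By Gr\"un's Lemma, the upper central series
of a perfect group stops at its centre.  By the five-term exact
sequence in homology, the kernel of a perfect central extension of~$G$
is a quotient of~$H_{2}(G)$.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
  Let $w$ and~$\Gamma$ be as in Proposition~\ref{prop:third}, with
  $w$~written as a word in $x$ and~$y$.  Put $z = x^{3\ell}$.  For
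  integers $i_{2}$ and~$i_{3}$ to be chosen, let
  \begin{equation}
    \widetilde{\Gamma} = \gen{\, x,y \mid
      (x^{3}y^{-2j})^{\ell} = y^{2}, \;\;
      s_{1}ys_{2}^{-1}\beta^{-1}z^{i_{2}} = 1, \;\;
      wz^{i_{3}} = 1 \,} .
    \label{eq:pres}
  \end{equation}
  The first relation says that $c$~is a power of~$bc^{-j}$.  So
  $c$~commutes with~$b$, and then $b^{\ell} = c^{j\ell+1} = c^{m}$.
  Conversely these two relations imply the first.  In particular $z =
  x^{3\ell} = y^{2m}$ is central in~$\widetilde{\Gamma}$, and
  $\widetilde{\Gamma}/\gen{z} = \Gamma$.

  We choose $i_{2}$ and~$i_{3}$ to make $\widetilde{\Gamma}$ perfect.
  As $3\ell$ and~$2m$ are coprime, the group defined by the first
  relation alone has abelianization~$\Z$, with $x \mapsto 2m$, \ $y
  \mapsto 3\ell$ and $z \mapsto 6\ell m$.  Let $\lambda_{2}$
  and~$\lambda_{3}$ be the images of $s_{1}ys_{2}^{-1}\beta^{-1}$
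  and~$w$.  Since $\Gamma$~is perfect,
  $\gcd(\lambda_{2},\lambda_{3},6\ell m) = 1$.  Choose~$i_{2}$ so that
  $\lambda = \lambda_{2} + 6\ell m\, i_{2}$ is non-zero, and let
  $i_{3}$~be the product of the primes that divide~$\lambda$ but
  not~$\lambda_{3}$.  Then $\lambda$ and $\lambda_{3} + 6\ell m\,
  i_{3}$ are coprime, so $\widetilde{\Gamma}$~is perfect.

  Let $\Delta$~be the quotient of~$\Gamma$ by the subgroup of those
  central elements that map trivially to~$G$.  By
  Proposition~\ref{prop:third}, it satisfies the hypotheses of
  Proposition~\ref{prop:central}.  Each of the three epimorphisms
  \[
  \widetilde{\Gamma} \longrightarrow \Gamma \longrightarrow \Delta
  \longrightarrow G
  \]
  therefore has central kernel.  So the kernel of $\widetilde{\Gamma}
  \to G$ lies in the third term of the upper central series
  of~$\widetilde{\Gamma}$, and it is central by Gr\"un's Lemma.  It is
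  then a quotient of~$H_{2}(G)$ and can be generated by $\mu$~elements.
  Adding these as relators to~\eqref{eq:pres} gives a presentation
  of~$G$ with $\mu+3$ relations.

  For the lower bound, suppose that $G = F/R$, where $F$~is free of
  finite rank~$r$.  The group~$G$ is perfect and non-trivial, so $r
  \geq 2$, and Hopf's formula gives $R/[R,F] \cong H_{2}(G) \oplus
  \Z^{r}$.  Hence at least $\mu + r$ elements are needed to
  generate~$R$ as a normal subgroup.
\end{proof}

In Section~\ref{sec:examples} we check that $V$ and the groups~$nV$ are
admissible with trivial Schur multiplier, and that every finitely
presented group embeds in an admissible group with trivial Schur
multiplier.  Theorems~\ref{thm:V} and~\ref{thm:nV} and the first
assertion of Corollary~\ref{cor:embed} then follow, the presentation in
each case being~\eqref{eq:pres}.  The second assertion of the corollary
follows by embedding a finitely presented group with unsolvable word
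problem.

\paragraph{Remarks}
\begin{enumerate}
\item The words $\kappa$,~$\beta$ and~$w$ are specified by their
  properties and we have not written them out.  The construction makes
  them long, so for calculations in~$V$ the presentations
  of~\cite{BQ} remain preferable.

\item The obvious route to two relations is to merge the second and
  third relations of~\eqref{eq:pres}.  The difficulty is that the
  commutation relations with which we separate the factors of~$w$ are
  themselves deduced from the second relation.  We have found no way
  around this.
\end{enumerate}

\section{Verification of the generators}
\label{sec:gens}

In this section we work in~$G$.  Lemma~\ref{lem:union} corresponds to
\cite[Lemma~5.2]{BEH}.  The proof of Lemma~\ref{lem:twogen} adapts the
method of \cite[Theorem~5.15]{BEH} so that both generators fix
prescribed sets.

\begin{proof}[Proof of Lemma~\ref{lem:union}]
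  Let $K$~be a proper clopen subset of $E \cup F$.  By symmetry, we may
  assume that $K$~does not contain~$F$.  By
  Lemma~\ref{lem:basic}\ref{basic:trans}, some $g \in G(F)$ maps $K
  \cap F$ into $E \cap F$.  Then $Kg \subseteq E$, so $G(K)^{g} \leq
  G(E)$ and hence $G(K) \leq \gen{G(E),G(F)}$.  As $K$~varies, the
  subgroups~$G(K)$ generate a normal subgroup of $G(E \cup F)$ that
  acts non-trivially on~$\C$.  Now apply
  Lemma~\ref{lem:basic}\ref{basic:iso}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:twogen}]
  By~A3, the conjugates of a cycle of order~$p$ generate~$G$, so $G$~is
  generated by finitely many elements $f_{1},\dots,f_{r}$ of order~$p$.
  The group induced by~$G$ on~$\C$ is non-abelian, so we may assume
  that $[f_{1},f_{2}]$ acts non-trivially on~$\C$.  Put $\delta = 2r+2$
  and
  \[
  n_{1} = 3\delta, \qquad n_{2} = 2\delta, \qquad
  n_{i} = 2i \quad \text{for $3 \leq i \leq r$}.
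  \]
  Let $q > 4\delta$.  Partition~$\C$ into sets
  $O,E_{0},E_{1},\dots,E_{q-1}$, and let $h$~be a cycle on
  $(E_{0},\dots,E_{q-1})$.  Using
  Lemma~\ref{lem:basic}\ref{basic:iso}, regard the~$f_{i}$ as
  generators of~$G(E_{0})$.  Partition~$E_{0}$ into
  $F_{1},\dots,F_{p-1}$, let $k_{0}$~be a cycle on
  $(O,F_{1},\dots,F_{p-1})$, and put
  \[
  k = k_{0} \prod_{i=1}^{r} f_{i}^{\,h^{n_{i}}} .
  \]
  The factors are supported on disjoint sets, so $k$~has order~$p$.  We
  claim that $H = \gen{h,k}$ is equal to~$G$.

  The element~$k^{h}$ maps~$O$ into~$E_{1}$.  It fixes~$E_{0}$ and each
  $E_{n_{i}}$, since the~$n_{i}$ are even.  Thus $u = k^{k^{h}}$ agrees
  with~$k$ on each~$E_{n_{i}}$, and $u$~is supported on the union of
  the sets~$E_{n}$ with $n \in I = \{0,1,n_{1},\dots,n_{r}\}$.  The
  sets $I$ and $I + \delta$ lie in $\{0,\dots,q-1\}$ and have
  only~$3\delta$ in common.  Therefore
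  \[
  [u,u^{h^{\delta}}] = [f_{1},f_{2}]^{h^{3\delta}} ,
  \]
  and so $[f_{1},f_{2}] \in H \cap G(E_{0})$.  The conjugate of~$k$
  by~$h^{-n_{i}}$ lies in~$H$ and agrees with~$f_{i}$ on~$E_{0}$.  It
  follows that $H \cap G(E_{0})$ is normal in~$G(E_{0})$, and hence
  that $G(E_{0}) \leq H$.  Since $p \geq 3$, the set~$E_{0}k$
  meets~$E_{0}$, and it contains~$O$.  Lemma~\ref{lem:union} gives $G(O
  \cup E_{0}) \leq H$.  Conjugating by the powers of~$h$ and using
  Lemma~\ref{lem:union} again, we conclude that $H = G$.

  Here $h$~fixes~$O$ and $k$~fixes~$E_{1}$.  Given $E$,~$E'$ and~$E''$
  as in the statement, there is a $G$-map from~$\C$ to~$E$ under which
  the image of~$O$ contains~$E'$ and the image of~$E_{1}$
  contains~$E''$.  Conjugating $h$ and~$k$ by it gives the required
  generators.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gens}]
  We return to the notation of Section~\ref{sec:derive}.  Clearly
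  $\gen{a,c} \leq G(X)$.  The element~$c$ is the product of the
  commuting elements $e^{2}$,~$h^{2}$ and~$(k^{a^{-1}})^{2}$, whose
  orders $2$,~$q$ and~$5$ are pairwise coprime.  So $\gen{a,c}$
  contains~$e^{2}$ and $\gen{h,k} = G(Y)$.  As $Ye^{2} = W_{1} \cup
  W_{2} \cup O_{3}$ meets~$Y$, Lemma~\ref{lem:union} shows that
  $\gen{a,c}$ contains $G(D_{2} \cup W_{1})$.  Conjugating by~$a$, it
  also contains $G(D_{0} \cup W_{2})$ and $G(D_{1} \cup W_{0})$, and
  hence it contains~$G(X)$.

  Next, $b^{y} = b^{d} = (h')^{d}k'$, so $\gen{b,b^{y}} \leq G(U)$.  In
  each of $b$ and~$b^{y}$ the two factors commute and have coprime
  orders.  Hence $\gen{b,b^{y}}$ contains $\gen{h',k'} = G(D_{0} \cup
  B_{0} \cup B_{1})$ and its conjugate by~$d$, which is $G(B_{0} \cup
  B_{2})$.  These generate~$G(U)$ by Lemma~\ref{lem:union}.  Finally,
  $X$ and~$U$ meet and cover~$\C$, so $\gen{x,y} = G$.
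\end{proof}

\section{Constructing the third relation}
\label{sec:third}

We now work in the group~$S$ of Equation~\eqref{eq:S}, with the aim of
proving Proposition~\ref{prop:third}.  The first three relations of~$S$
give $a^{3} = \sigma^{2} = 1$ and $x \in \gen{a,b}$.  They also show
that $b$~commutes with~$A$, and so with $\sigma$,~$s_{1}$ and~$s_{2}$.
Let $Z$~be the centralizer of~$P$ in~$S$.  Since $c$~commutes with both
$b$ and~$y$, we have $c \in Z$.

\subsection{Two sequences of subgroups}

\begin{lemma}
  \label{lem:contract}
  For $i = 1,2$, we have
  \[
  P^{s_{i}^{-1}} \leq P, \qquad
  Q^{s_{i}} = P^{a^{i}} \leq Q, \qquad
  Z^{s_{i}} \leq Z .
  \]
\end{lemma}

\begin{proof}
  Conjugate~$b$ by the two sides of each of the equations $s_{1}y =
  \beta s_{2}$ and $s_{2}y^{-1} = \beta^{-1}s_{1}$.  This gives
  \[
  b^{y} = (b^{\beta})^{s_{2}}
  \qquad \text{and} \qquad
  b^{y^{-1}} = (b^{\beta^{-1}})^{s_{1}} .
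  \]
  Now $b^{y^{-1}} = b^{y}$, because $y^{2}$~commutes with~$b$.  Also
  $\beta \in P$, and $s_{i}$~commutes with~$b$.  So both generators
  of~$P$ lie in~$P^{s_{i}}$, which proves the first inclusion.  Since
  $s_{1}^{-1} = a^{2}\sigma$ and $s_{2}^{-1} = a\sigma$, this inclusion
  says that $P^{a^{2}}$ and~$P^{a}$ lie in $P^{\sigma} = Q$.  Moreover
  $Q^{s_{i}} = P^{\sigma\sigma a^{i}} = P^{a^{i}}$.  Lastly,
  $Z^{s_{i}}$~is the centralizer of~$P^{s_{i}}$, which contains~$P$.
\end{proof}

For $i \geq 0$, put
\[
t_{i} = s_{1}s_{2}^{\,i}, \qquad Q_{i} = Q^{t_{i}}, \qquad
Z_{i} = Z^{t_{i}} .
\]
By Lemma~\ref{lem:contract}, each~$Q_{i}$ is contained in~$Q$.

\begin{lemma}
  \label{lem:commute}
  If $i \neq i'$, then $Q_{i}$~commutes with~$Z_{i'}$.
\end{lemma}

\begin{proof}
  We have $s_{2} = s_{1}a$ and $s_{1} = s_{2}a^{2}$.  So, by
  Lemma~\ref{lem:contract},
  \[
  [Q^{s_{1}},Z^{s_{2}}] = [P,Z^{s_{1}}]^{a} = 1
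  \qquad \text{and} \qquad
  [Q^{s_{2}},Z^{s_{1}}] = [P,Z^{s_{2}}]^{a^{2}} = 1 .
  \]
  Let $i < i'$ and put $g = s_{2}^{\,i}$.  Then $Q_{i} =
  (Q^{s_{1}})^{g}$ and $Z_{i} = (Z^{s_{1}})^{g}$, while the same lemma
  gives $Q_{i'} \leq (Q^{s_{2}})^{g}$ and $Z_{i'} \leq
  (Z^{s_{2}})^{g}$.  Hence $[Q_{i},Z_{i'}] = [Q_{i'},Z_{i}] = 1$.
\end{proof}

The next lemma is the step in which one relation yields arbitrarily
many.

\begin{lemma}
  \label{lem:separate}
  Let $v,\rho_{1},\dots,\rho_{r} \in Q$ and put
  \begin{equation}
    \tau = \prod_{i=1}^{r} \rho_{i}^{\,s_{1}t_{i}}, \qquad
    w = (c^{-1}v)^{s_{1}} \, \tau .
    \label{eq:w}
  \end{equation}
  Then, in $S/\ncl{w}$, each~$\rho_{i}$ commutes with~$c$.
\end{lemma}

\begin{proof}
  Work in $S/\ncl{w}$, where
  \begin{equation}
    c^{s_{1}} = v^{s_{1}} \, \rho_{1}^{\,s_{1}t_{1}} \cdots
    \rho_{r}^{\,s_{1}t_{r}} .
    \label{eq:w=1}
  \end{equation}
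  As $t_{0} = s_{1}$, the left-hand side lies in~$Z_{0}$, and the
  factors on the right lie in $Q_{0},Q_{1},\dots,Q_{r}$ respectively.
  In particular, $c^{s_{1}}$ lies in~$Q$ as well as in~$Z$.  For $1
  \leq i \leq r$, the element $c_{i} = c^{s_{1}t_{i}}$ therefore lies
  in both $Q_{i}$ and~$Z_{i}$.

  Apply Lemma~\ref{lem:commute}.  Since $c_{i} \in Q_{i}$, it commutes
  with the left-hand side of~\eqref{eq:w=1}.  Since $c_{i} \in Z_{i}$,
  it commutes with each factor on the right other
  than~$\rho_{i}^{\,s_{1}t_{i}}$.  So it commutes with that factor too,
  and conjugating by $(s_{1}t_{i})^{-1}$ gives $[c,\rho_{i}] = 1$.
\end{proof}

\subsection{\boldmath The normal closure of~$c$}

To make use of Lemma~\ref{lem:separate}, we must show that the
conjugates of~$c$ are plentiful.  Let $J$~be the normal closure of~$c$
in~$S$, and put $C = \gen{c,c^{a},c^{a^{2}}}$.  Then $C$~is normal
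in~$A$, so $\sigma \in C$ by~\eqref{eq:s}.

\begin{lemma}
  \label{lem:J}
  \begin{enumerate}
  \item
    \label{J:gen}
    $S = \gen{P,C}$, and $S$~is the normal closure of~$b$.
  \item
    \label{J:conj}
    $J$~is generated by the subgroups~$C^{g}$ with $g \in P$.
  \item
    \label{J:onto}
    $\pi$~maps $P \cap J$ onto~$G(U)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  \ref{J:gen}~The last relation of~$S$ can be written as $y =
  \beta^{\sigma a}a$.  The subgroup $H = \gen{P,C}$ contains $Q =
  P^{\sigma}$, so it contains $P^{a}$ and~$P^{a^{2}}$ by
  Lemma~\ref{lem:contract}.  Hence $a$~normalizes~$H$.  It follows that
  $y \in Ha$ and that $c = y^{2} \in Ha^{2}$.  As $c \in H$ and $a^{3}
  = 1$, we deduce that $H$~contains~$a$, and so also $x$ and~$y$.

  In $S/\ncl{b}$ we have $\beta = 1$, so $y = a$.  But $y^{2m} = a^{3}
  = 1$ and $2m$~is coprime to~$3$.  Thus $y = a = 1$, and the quotient
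  is trivial.

  \ref{J:conj}~The subgroup generated by these~$C^{g}$ lies in~$J$,
  contains~$C$ and is normalized by~$P$.  By~\ref{J:gen} it is normal
  in~$S$, so it equals~$J$.

  \ref{J:onto}~The element $t = s_{1}s_{2} = \sigma\sigma^{a^{-1}}$
  lies in~$J$, and $P^{t^{-1}} \leq P$ by Lemma~\ref{lem:contract}.
  Hence $[g,t^{-1}] \in P \cap J$ for every $g \in P$.  If all these
  commutators acted trivially on~$\C$, then the action of~$\bar{t}$
  on~$\C$ would commute with that of~$G(U)$.  So $\bar{t}$~would
  preserve the set~$W$ of points of~$\C$ fixed by~$G(U)$, whereas
  $W\bar{t} \subseteq W_{2}$.  Thus the image of $P \cap J$ is a normal
  subgroup of~$G(U)$ that acts non-trivially on~$\C$, and
  Lemma~\ref{lem:basic}\ref{basic:iso} applies.
\end{proof}

\subsection{\boldmath The choice of~$w$}

\begin{proof}[Proof of Proposition~\ref{prop:third}]
  We choose three finite sets.  By Lemma~\ref{lem:J}\ref{J:onto}, there
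  is a finite set $K \subseteq P \cap J$ whose image generates~$G(U)$.
  Since $P$~is finitely generated and $P/(P \cap N) \cong G(U)$ is
  finitely presented, there is a finite set $R \subseteq P \cap N$ that
  generates $P \cap N$ as a normal subgroup of~$P$.  After
  enlarging~$R$, we may assume that $P = \gen{K,R}$.  By
  Lemma~\ref{lem:J}\ref{J:conj}, there is a finite set $T \subseteq P$
  containing~$1$ such that
  \begin{equation}
    K \subseteq \gen{\, C^{g} \mid g \in T \,} .
    \label{eq:T}
  \end{equation}
  Let $\rho_{1},\dots,\rho_{r}$ be a list of the elements
  \[
  \rho^{\,g^{-1}a^{i}} \qquad (\rho \in R, \;\; g \in T, \;\; i = 1,2).
  \]
  These lie in $Q \cap N$ by Lemma~\ref{lem:contract}.  Define~$\tau$
  as in~\eqref{eq:w}, so that $\tau \in N$.

  Next we choose $v \in Q$ such that
  \begin{equation}
    \bar{v} = \bar{c} \qquad \text{and} \qquad v^{s_{1}}\tau \in bJ .
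    \label{eq:v}
  \end{equation}
  To see that this is possible, note that $S = PJ$ by
  Lemma~\ref{lem:J}\ref{J:gen}.  Hence $S = QJ$, and some $v \in Q$
  satisfies the second condition.  By Lemma~\ref{lem:J}\ref{J:onto},
  the subgroup $Q \cap J$ maps onto the image $G(\C \setminus W_{0})$
  of~$Q$, which contains~$\bar{c}$.  Multiplying~$v$ by a suitable
  element of $Q \cap J$ therefore arranges the first condition without
  disturbing the second.

  Define~$w$ by~\eqref{eq:w} and let $\Gamma = S/\ncl{w}$.
  By~\eqref{eq:v}, we have $w \in N$ and $w \in bJ$.  As $S$~is the
  normal closure of~$b$, it follows that $\Gamma$~is the normal closure
  of~$c$.  The abelianization of~$\Gamma$ is thus generated by~$b$ and
  also by~$c$.  Since $b^{\ell} = c^{m} = 1$ with $\ell$ and~$m$
  coprime, $\Gamma$~is perfect.  This proves~(i).

  Now work in~$\Gamma$, and let $\rho \in R$ and $g \in T$.  The
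  element $\rho^{\,g^{-1}}$ lies in~$P$, so it commutes with~$c$.  By
  Lemma~\ref{lem:separate}, it also commutes with $c^{a^{-1}}$
  and~$c^{a^{-2}}$.  Hence $\rho$~centralizes~$C^{g}$.
  By~\eqref{eq:T}, the set~$R$ centralizes $H = \gen{K,C}$.  But
  \[
  \Gamma = \gen{P,C} = \gen{H,R} ,
  \]
  so $H$~is normal in~$\Gamma$.  As $H$~contains~$c$, it is the whole
  of~$\Gamma$.  Therefore $R$~is central in~$\Gamma$, and (ii)~follows.

  Finally, $\tau$~is a product of conjugates of elements of~$R$, so it
  too is central in~$\Gamma$.  The relation $w = 1$ now reads $c =
  v\tau$, which proves~(iii).
\end{proof}

\section{Final details for the proofs}
\label{sec:final}

\subsection{\boldmath The kernel of $\Delta \to G$ is central}

Here we prove Proposition~\ref{prop:central}.  We work in~$\Delta$ and
continue to write $\pi$ and $g \mapsto \bar{g}$ for the map to~$G$.
The idea is to copy the subgroups~$G(F)$ into~$\Delta$ in a coherent
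way, and then to follow these copies along a word that represents an
element of the kernel.

For a clopen set $E \subseteq X$, a \emph{lift over~$E$} is a subgroup
$H \leq \Delta$ that $\pi$~maps isomorphically onto $G(B \cup E)$.  For
each clopen set $E' \subseteq E$, such an~$H$ contains a unique lift
over~$E'$, which we denote by~$H[E']$.  Since $B \neq \emptyset$,
Lemma~\ref{lem:union} shows that
\begin{equation}
  H[E_{1} \cup E_{2}] = \gen{H[E_{1}],H[E_{2}]}
  \qquad \text{for clopen sets $E_{1},E_{2} \subseteq E$}.
  \label{eq:liftgen}
\end{equation}
If $g \in A$, then $H^{g}$~is a lift over~$E\bar{g}$.

By hypothesis, $P$~is a lift over~$D_{0}$.  So $P_{i} = P^{a^{i}}$ is a
lift over~$D_{i}$ for $i = 0,1,2$, and $Q$~is a lift over $X \setminus
W_{0}$.  By Lemma~\ref{lem:contract}, we have $P_{1} = Q[D_{1}]$ and
$P_{2} = Q[D_{2}]$.  Thus $P_{1}[\emptyset] = P_{2}[\emptyset]$, and
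conjugating by~$a^{-1}$ shows that $P_{0}[\emptyset]$ is the same
subgroup.

Call a lift~$H$ over~$E$ \emph{standard} if
\[
H[E \cap D_{i}] = P_{i}[E \cap D_{i}] \qquad \text{for $i = 0,1,2$}.
\]
By the previous paragraph, the lifts~$P_{i}$ and~$Q[W]$ are standard.
A lift contained in a standard lift is standard.
Equation~\eqref{eq:liftgen} has two further consequences: there is at
most one standard lift over a given set, and a lift~$H$ over $E_{1}
\cup E_{2}$ is standard provided that $H[E_{1}]$ and~$H[E_{2}]$ are.

\begin{lemma}
  \label{lem:standard}
  Over each proper clopen subset~$E$ of~$X$ there is a standard
  lift~$L(E)$, and $L(E)^{g} = L(E\bar{g})$ for all $g \in A$.
\end{lemma}

\begin{proof}
  Let $H$~be a standard lift over~$E$.  Then $H^{a}$~is standard,
  because $a$~permutes the~$P_{i}$.  We show that $H^{c}$~is standard.
  The subgroup $H[E \cap D_{0}]$ lies in~$P$, so $c$~centralizes it.
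  By uniqueness, $H[E \cap W] = Q[E \cap W]$.  Since $c \in Q$ and
  $\bar{c}$~preserves~$W$, the conjugate of this subgroup by~$c$ is
  $Q[(E \cap W)\bar{c}]$, which is standard.  So $H^{c}$~is a lift over
  the union of $E \cap D_{0}$ and $(E \cap W)\bar{c}$ that is standard
  over each of these sets, and hence is standard.

  As $a$ and~$c$ have finite order, conjugation by any element of~$A$
  preserves standard lifts.  The image of~$A$ is~$G(X)$, which is
  transitive on the non-empty proper clopen subsets of~$X$.  So there
  is a standard lift over each of these sets, namely a conjugate
  of~$P$.  Over the empty set we have~$P[\emptyset]$.
\end{proof}

Let $F$~be a clopen subset of~$\C$ that does not contain~$X$.  Choose a
proper clopen subset~$E$ of~$X$ with $F \subseteq B \cup E$, and let
$M(F)$~be the preimage of~$G(F)$ in~$L(E)$.  This subgroup does not
depend on the choice of~$E$, since $L(E)$~contains $L(F \cap X)$.

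\begin{lemma}
  \label{lem:track}
  If $F$~does not contain~$W$ and $g \in A \cup P$, then $M(F)^{g} =
  M(F\bar{g})$.
\end{lemma}

\begin{proof}
  For $g \in A$, this follows from Lemma~\ref{lem:standard}.  Let $g
  \in P$.  The set $E = (F \cap X) \cup D_{0}$ is a proper subset
  of~$X$, and $L(E)$~contains both~$M(F)$ and $P = L(D_{0})$.  The
  assertion now follows because $\pi$~is injective on~$L(E)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:central}]
  Let $u$~lie in the kernel of $\Delta \to G$.  By
  Lemma~\ref{lem:J}\ref{J:gen}, we can write $u = g_{1}\cdots g_{r}$
  with each $g_{i} \in A \cup P$.  Put $u_{i} = g_{1} \cdots g_{i}$ for
  $0 \leq i \leq r$.  Fix a partition of~$W$ into three parts.  Choose
  a partition $F_{1},\dots,F_{n}$ of~$U$ so fine that each set
  $F_{\nu}\bar{u}_{i}$ meets at most one of these three parts.

  Let $F = F_{1} \cup F_{\nu}$, where $1 \leq \nu \leq n$.  None of the
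  sets~$F\bar{u}_{i}$ contains~$W$, so repeated use of
  Lemma~\ref{lem:track} gives $M(F)^{u} = M(F\bar{u}) = M(F)$.  Since
  $\pi$~is injective on~$M(F)$ and $\bar{u} = 1$, the element~$u$
  centralizes~$M(F)$.  As $\nu$~varies, these subgroups generate $M(U)
  = P$, by Lemma~\ref{lem:union}.

  Hence the kernel centralizes~$P$.  Being normal, it centralizes the
  normal closure of~$P$, which is~$\Delta$ by
  Lemma~\ref{lem:J}\ref{J:gen}.
\end{proof}

\subsection{\boldmath The groups $V$, $nV$ and~$V(H)$}
\label{sec:examples}

It remains to supply the admissible groups used in
Section~\ref{sec:prelims}.

The group~$nV$, where $1V = V$, acts on the Cantor space~$\C^{n}$.  Its
elements are the homeomorphisms obtained from two partitions
of~$\C^{n}$ into the same number of basic open sets, by mapping the
parts of one to the parts of the other by prefix substitutions.  Take
$\Omega$ to be a point.  Condition~A1 follows from this description.
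Every non-empty clopen set can be partitioned into any sufficiently
large number of basic open sets, which gives~A2.  These groups are
finitely presented and simple \cite{CFP,Brin-baker,HM}, which is~A3.
Szymik and Wahl~\cite{SW} proved that $V$~is integrally acyclic, and
Li~\cite{Li} proved the same for every~$nV$.  In particular, their
Schur multipliers are trivial.  This completes the proofs of
Theorems~\ref{thm:V} and~\ref{thm:nV}.

Now let $H$~be a finitely presented group and take $\Omega = H$.  The
\emph{labelled Thompson group}~$V(H)$, which goes back to
Thompson~\cite{Thompson}, consists of the permutations
\[
(\omega,h) \mapsto (\omega v,\; h f(\omega))
\]
of $\C \times H$, where $v \in V$ and $f \colon \C \to H$ is locally
constant.  It contains~$V$, and the constant functions~$f$ give a copy
of~$H$.  The group~$V(H)$ is finitely presented because $H$~is
(see~\cite{WWZZ}), and it is integrally acyclic by a theorem of Palmer
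and Wu \cite[Theorem~A]{PW}.  The following lemma therefore completes
the proof of Corollary~\ref{cor:embed}.

\begin{lemma}
  The group~$V(H)$ is admissible.
\end{lemma}

\begin{proof}
  Conditions A1 and~A2 follow from the same conditions for~$V$.  Let
  $K$~be a normal subgroup that acts non-trivially on~$\C$.  Choose $g
  \in K$ and a non-empty clopen set~$E$ disjoint from~$Eg$.  If $u$
  and~$v$ are non-commuting elements of~$V$ supported on~$E$, then
  \[
  [u^{-1}u^{g},v] = [u^{-1},v]
  \]
  is a non-trivial element of $K \cap V$.  As $V$~is simple, $V \leq
  K$.

  For $h \in H$ and a non-empty proper clopen set~$F$, let $h_{F}$~be
  the element of~$V(H)$ given by the identity of~$V$ and the function
  with value~$h$ on~$F$ and value~$1$ elsewhere.  For fixed~$h$, these
  elements are conjugate under~$V$, so they are all congruent
  modulo~$K$.  Moreover $h_{F \cup F'} = h_{F}h_{F'}$ when $F$ and~$F'$
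  are disjoint and do not cover~$\C$.  Hence every~$h_{F}$ lies in~$K$.
  These elements and~$V$ generate~$V(H)$, so $K = V(H)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} G. Baumslag and T. Taylor, The centre of groups with one
  defining relator, \textit{Math. Ann.} \textbf{175} (1968), 315--319.

\bibitem{BDHH} C. Bleak, C. Donoven, S. Harper and J. Hyde, Generating
  simple vigorous groups, arXiv:2607.21754 (2026).

\bibitem{BEH} C. Bleak, L. Elliott and J. Hyde, Sufficient conditions
  for a group of homeomorphisms of the Cantor set to be 2-generated,
  \textit{J. Inst. Math. Jussieu} (2024); arXiv:2008.04791.

\bibitem{BQ} C. Bleak and M. Quick, The infinite simple group~$V$ of
  Richard~J. Thompson: presentations by permutations, \textit{Groups
    Geom. Dyn.} \textbf{11} (2017), 1401--1436.

\bibitem{Borisov} V. V. Borisov, Simple examples of groups with
  unsolvable word problem, \textit{Mat. Zametki} \textbf{6} (1969),
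  521--532.

\bibitem{Brin-higher} M. G. Brin, Higher dimensional Thompson groups,
  \textit{Geom. Dedicata} \textbf{108} (2004), 163--192.

\bibitem{Brin-baker} M. G. Brin, On the baker's map and the simplicity
  of the higher dimensional Thompson groups~$nV$, \textit{Publ. Mat.}
  \textbf{54} (2010), 433--439.

\bibitem{CR} C. M. Campbell and E. F. Robertson, A deficiency zero
  presentation for $\mathrm{SL}(2,p)$, \textit{Bull. London Math. Soc.}
  \textbf{12} (1980), 17--20.

\bibitem{CFP} J. W. Cannon, W. J. Floyd and W. R. Parry, Introductory
  notes on Richard Thompson's groups, \textit{Enseign. Math.}
  \textbf{42} (1996), 215--256.

\bibitem{GKKL} R. M. Guralnick, W. M. Kantor, M. Kassabov and
  A. Lubotzky, Presentations of finite simple groups: a computational
  approach, \textit{J. Eur. Math. Soc.} \textbf{13} (2011), 391--458.

\bibitem{HM} J. Hennig and F. Matucci, Presentations for the
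  higher-dimensional Thompson groups~$nV$, \textit{Pacific J. Math.}
  \textbf{257} (2012), 53--74.

\bibitem{KLR} M. Kegel, S. Y. Li and Q. Ren, Small undecidable groups
  and unrecognizable 4-manifolds, arXiv:2609.10461 (2026).

\bibitem{Li} X. Li, Ample groupoids, topological full groups, algebraic
  K-theory spectra and infinite loop spaces, \textit{Forum Math. Pi}
  \textbf{13} (2025); arXiv:2209.08087.

\bibitem{MPS} S. Meskin, A. Pietrowski and A. Steinberg, One-relator
  groups with center, \textit{J. Austral. Math. Soc.} \textbf{16}
  (1973), 319--323.

\bibitem{PW} M. Palmer and X. Wu, Embedding groups into acyclic groups,
  arXiv:2510.16879 (2025).

\bibitem{Quick} M. Quick, Permutation-based presentations for Brin's
  higher-dimensional Thompson groups~$nV$, \textit{J. Aust. Math. Soc.}
  \textbf{116} (2024); arXiv:1901.04409.

\bibitem{SW} M. Szymik and N. Wahl, The homology of the
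  Higman--Thompson groups, \textit{Invent. Math.} \textbf{216} (2019),
  445--518.

\bibitem{Thompson} R. J. Thompson, Embeddings into finitely generated
  simple groups which preserve the word problem, in \textit{Word
    Problems~II}, North-Holland, Amsterdam, 1980, 401--441.

\bibitem{WWZZ} F. Wu, X. Wu, M. Zhao and Z. Zhou, Embedding groups into
  boundedly acyclic groups, arXiv:2407.07703 (2024).

\end{thebibliography}

\end{document}
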